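\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Krylov's estimate in infinite dimensions]{A Space-Time Entropy Inequality and Krylov's Estimate in Infinite Dimensions}
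\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Krylov's estimate for It\^o processes to infinite dimensions. The covariance of the process is an arbitrary adapted, uniformly elliptic operator at bounded Hilbert--Schmidt distance from the identity. Neither continuity nor smallness is assumed. We prove that the expected time integral of a function along the process is bounded by its $L^q$ norm with respect to the Gaussian heat kernel. The constant is universal, and $q$ does not depend on the dimension. It grows linearly with the log-determinant divergence of the covariance from the identity, which is the optimal order.

The main step is a bound on the time-integrated relative entropy of the marginal laws, proved with the Brenier map. An adapted Calder\'on--Zygmund decomposition in time upgrades this bound to the $L^q$ estimate. As consequences, stochastic evolution equations with Borel diffusion coefficients in this class have weak solutions, and their stationary laws have $L^p$ densities with respect to the Gaussian equilibrium.
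\end{abstract}

\maketitle

\section{Introduction}

The theory of diffusions with discontinuous coefficients rests on an inequality of Krylov~\cite[Chapter 2]{Kry80}, the probabilistic counterpart of the Aleksandrov--Bakelman--Pucci maximum principle. Let $X$ be an It\^o process in $\RR^n$ with bounded drift and with bounded, uniformly elliptic covariance. Then
\begin{equation}\label{eq:classical}
   \EE\int_0^T f(t,X_t)\ud t\le C\norm{f}_{L^{n+1}((0,T)\times\RR^n)}
   \qquad\text{for all Borel } f\ge0 .
\end{equation}
The coefficients need only be adapted. For this reason \eqref{eq:classical} survives approximation, and it yields weak solutions of equations with Borel coefficients. It is also a basic tool in stochastic control and in the regularity theory of Krylov and Safonov~\cite{KS80}.

In this work we address the problem of finding such an estimate in infinite dimensions. We consider
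\begin{equation}\label{eq:sde}
   \ud X_t=(-\Lambda X_t+b_t)\ud t+a_t^{1/2}\ud W_t,\qquad X_0=x,
\end{equation}
where $W$ is a cylindrical Brownian motion on $\ell^2$, $\Lambda$ is a diagonal operator with arbitrary eigenvalues $\lambda_i\ge0$, and $a,b$ are adapted. The case $\Lambda=0$ describes diffusions on an abstract Wiener space, and unbounded $\Lambda$ describes stochastic parabolic equations. In place of Lebesgue measure we use the Gaussian law $\gamma_t(x,\cdot)$ that $X_t$ has when $a=I$ and $b=0$. If $\Lambda=0$, $b=0$ and $a$ is constant, the Feldman--H\'ajek theorem shows that the law of $X_t$ is singular with respect to $\gamma_t(x,\cdot)$ unless $a$ is invertible and $a-I$ is Hilbert--Schmidt. This condition is equivalent to the finiteness of
\begin{equation*}
   \cD(a)=\tr\,(a-I-\log a).
\end{equation*}
The question is whether a bound on $\cD(a_t)$ suffices when $a_t$ is merely adapted.

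The usual methods do not decide this. The exponent in \eqref{eq:classical} diverges with $n$. Girsanov's theorem handles the drift, but a change of covariance makes the laws on path space mutually singular. Finally, no estimate can hold at a fixed time: Fabes and Kenig~\cite{FK81} constructed a one-dimensional diffusion with a continuous, uniformly elliptic coefficient whose law at a given time is singular.

Earlier infinite-dimensional results allow a rough drift, but require regularity of the covariance. For additive noise, uniqueness is known for measurable or continuous drifts~\cite{DFPR13,Pri19}, and invariant measures are absolutely continuous with respect to the Gaussian one~\cite{Shi87,BR95}. For variable covariance, weak existence is known under continuity~\cite{GG94}, uniqueness under H\"older conditions~\cite{Zam00,ABGP06,BP11}, and regularity of invariant measures under differentiability conditions~\cite{BKR96}. The entropy bounds of~\cite{BRS16} for two diffusions with different covariances also involve derivatives of the coefficients. We are not aware of an infinite-dimensional form of \eqref{eq:classical} for general measurable covariances.

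\subsection*{Main results}
Write $\mu_t$ for the law of $X_t$. All results below hold both in $\RR^n$ and in infinite dimensions, with constants that depend on neither $n$ nor $\Lambda$.

\medskip
\noindent (1) \textbf{Space-time entropy inequality.} Define the action
\begin{equation}\label{eq:action}
   \cA(t)=\biggl[\Bigl(\int_0^t\EE\,\cD(a_s)\ud s\Bigr)^{1/2}
   +\int_0^t\bigl(\EE\abs{b_s}^2\bigr)^{1/2}\ud s\biggr]^2 .
\end{equation}
Theorem~\ref{thm:entropy} states that
\begin{equation}\label{eq:intro-entropy}
   \int_0^T\Ent\bigl(\mu_t\mid\gamma_t(x,\cdot)\bigr)\ud t
   \le \cA(T)+\int_0^T\frac{\cA(t)}{2t}\ud t .
\end{equation}
No pointwise bound on $a$, $a^{-1}$ or $b$ is needed.

Differentiating the entropy in time would produce derivatives of $a$. We differentiate the squared Wasserstein distance between $\mu_t$ and $\gamma_t(x,\cdot)$ instead. The covariance then appears only through $\tr(a(I-\nabla\Theta))$, where $\Theta$ is the Brenier map. Since $\nabla\Theta$ is positive, this term is at most $\cD(a)-\log\det\nabla\Theta$, and the Monge--Amp\`ere equation turns the determinant into the entropy.

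Serre~\cite{Ser18} tested positive tensors against Brenier maps in his theory of compensated integrability. The dimension-free entropic form of this device is the stress estimate of Lu, which Li and Lu~\cite[Sections 2--3]{LL26} integrate in time to prove a space-time logarithmic Sobolev inequality for kinetic paths. There the tensor is a conditional velocity covariance and it enters the second derivative of the distance. Here it is the rate of quadratic variation and it enters the first derivative. The entropy identity is the one used in transport proofs of Gaussian inequalities~\cite{CE02,Kol10}.

\medskip
\noindent (2) \textbf{Dimension-free Krylov estimate.} Suppose that $\cD(a_t)+T\abs{b_t}^2\le K$. Our main result, Theorem~\ref{thm:krylov}, is
\begin{equation}\label{eq:intro-krylov}
   \frac1T\,\EE\int_0^Tf(t,X_t)\ud t
   \le4\biggl(\frac1T\int_0^T\!\!\int f(t,y)^q\,\gamma_t(x,\mathrm dy)\ud t\biggr)^{1/q},
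   \qquad q=10^6(1+K).
\end{equation}
We have not optimized the numerical factor. The order of $q$ is optimal, since no exponent below $1+K$ works in all dimensions (Proposition~\ref{prop:sharp}).

For a set of small Gaussian measure $\varepsilon$, inequality \eqref{eq:intro-entropy} bounds the expected occupation time only by a multiple of $1/\log(1/\varepsilon)$. To obtain a power of $\varepsilon$, we enlarge the set repeatedly. Each enlargement multiplies its Gaussian measure by at most a constant and essentially doubles its occupation time. Self-improvement of this kind is familiar from~\cite{KS80,FS84}, where it relies on coverings in space whose constants depend on $n$. We subdivide only the time axis. Each dyadic interval is examined shortly before it begins, so that the selected intervals are disjoint and are chosen at stopping times.

\medskip
\noindent (3) \textbf{Equations with measurable coefficients.} Krylov's existence theorem extends to infinite dimensions: \eqref{eq:sde} has a weak solution whenever $a$ and $b$ are Borel functions of $(t,X_t)$ that satisfy the above bound (Corollary~\ref{cor:existence}). If $\inf_i\lambda_i>0$, every stationary law has a density in $L^p$, for some $p>1$, with respect to the Gaussian equilibrium (Corollary~\ref{cor:stationary}).

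\subsection*{Implications and discussion}
By duality, \eqref{eq:intro-krylov} says that $\mu_t$ has a density in $L^{q/(q-1)}(\gamma_t(x,\cdot))$ for almost every $t$. The example of~\cite{FK81} shows that exceptional times do occur. As an illustration, consider the Dirichlet problem on $(0,1)$ for
\begin{equation*}
   \ud u=\bigl(\partial_z^2u+g(u)\bigr)\ud t+\ud W+\sum_k\sigma_k(u)\ud B^k ,
\end{equation*}
where $\dot W$ is space-time white noise, the $B^k$ are Brownian motions independent of each other and of $W$, and $g,\sigma_k$ are Borel maps of $L^2(0,1)$ into itself. Here $a=I+\sum_k\sigma_k\otimes\sigma_k$, so $\cD(a)\le\sum_k\norm{\sigma_k}^2$. Our results apply as soon as $\norm g^2+\sum_k\norm{\sigma_k}^2$ is bounded. We make no claim of uniqueness in law, which fails for measurable covariances already in $\RR^3$~\cite{Nad97}.

\section{Setting and preliminaries}\label{sec:setting}

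The state space is either $\RR^n$ or $\RR^{\NN}$ with the product topology, and $\abs{\,\cdot\,}$ denotes the $\ell^2$ norm. For subsets of the time axis it denotes Lebesgue measure. Fix $\Lambda=\operatorname{diag}(\lambda_i)$ with $\lambda_i\ge0$, and set
\begin{equation*}
   Q_t=\int_0^t\e^{-2s\Lambda}\ud s,\qquad
   \gamma_t(x,\cdot)=\mathcal N(\e^{-t\Lambda}x,Q_t),\qquad
   P_tf(x)=\int f(y)\,\gamma_t(x,\mathrm dy).
\end{equation*}
We abbreviate $\gamma_t=\gamma_t(0,\cdot)$. Inspection of the diagonal entries gives
\begin{equation}\label{eq:Q}
   Q_t\le tI,\qquad Q_t^{-1}-2\Lambda=\e^{-2t\Lambda}Q_t^{-1}\le t^{-1}I .
\end{equation}

\begin{definition}[It\^o process]\label{def:ito}
Let $a_t=(a_t^{ij})$ and $b_t=(b^i_t)$ be progressively measurable, with $a_t$ symmetric and positive semidefinite. A continuous adapted process $X$ is an \emph{It\^o process with characteristics $(a,b)$} if
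\begin{equation*}
   M^i_t=X^i_t-X^i_0-\int_0^t(b^i_s-\lambda_iX^i_s)\ud s
\end{equation*}
are local martingales with $\langle M^i,M^j\rangle_t=\int_0^ta^{ij}_s\ud s$. Filtrations satisfy the usual conditions.
\end{definition}

The first $n$ coordinates of an It\^o process form an It\^o process in $\RR^n$ for the same filtration. Its characteristics are the leading blocks $(a^{(n)},b^{(n)})$.

For an $n\times n$ matrix $a\ge0$, let
\begin{equation*}
   \cD(a)=\tr a-n-\log\det a=2\Ent\bigl(\mathcal N(0,a)\mid\mathcal N(0,I)\bigr)\in[0,\infty],
\end{equation*}
where $\Ent(\mu\mid\nu)=\int\log(\mathrm d\mu/\mathrm d\nu)\ud\mu$ if $\mu\ll\nu$, and $\Ent(\mu\mid\nu)=\infty$ otherwise. The function $\cD$ is convex, and it does not increase on passing to a leading block. For an infinite matrix we set $\cD(a)=\sup_n\cD(a^{(n)})$.

\begin{lemma}\label{lem:matrix}
Let $a$ and $B$ be positive definite $n\times n$ matrices. Then
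\begin{gather}
   \norm{a^{1/2}-I}_{\HS}^2\le\cD(a)\le\norm{a^{-1}}\,\norm{a-I}_{\HS}^2,
   \qquad \e^{-\cD(a)-1}I\le a\le(2\cD(a)+2)I,\label{eq:D-bounds}\\
   \tr\bigl(a(I-B)\bigr)\le\cD(a)-\log\det B.\label{eq:stress}
\end{gather}
\end{lemma}

\begin{proof}
For $s>0$ we have $(\sqrt s-1)^2\le s-1-\log s\le(s-1)^2/s$. The middle term is also at least $-1-\log s$ and at least $s/2-1$. Applying these bounds to the eigenvalues of $a$ gives \eqref{eq:D-bounds}. Inequality \eqref{eq:stress} is a rearrangement of $\cD(a^{1/2}Ba^{1/2})\ge0$.
\end{proof}

Thus, in any dimension, a bound on $\cD(a)$ amounts to uniform ellipticity together with a bound on $\norm{a-I}_{\HS}$.

We use the following standard facts. Here $W_2$ is the quadratic Wasserstein distance on $\RR^n$.

\begin{enumerate}
\item[(F1)] \emph{Brenier map} \cite{Bre91,McC97}. Let $\rho,\tilde\rho$ be positive probability densities on $\RR^n$ with finite second moments. The optimal map from $\rho$ to $\tilde\rho$ is the gradient $\Theta$ of a finite convex function. The absolutely continuous part $\nabla\Theta$ of its distributional derivative satisfies $\rho=(\tilde\rho\circ\Theta)\det\nabla\Theta$ almost everywhere.

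\item[(F2)] \emph{Derivative of the distance} \cite[Theorem 23.9]{Vil09}. Let $\rho_t,\tilde\rho_t$ be weakly continuous curves of such densities. Suppose they solve continuity equations with velocities $v_t,\tilde v_t$ that are locally Lipschitz in space, uniformly in time, and that $\int_0^T\!\int(\abs{v_t}^2\rho_t+\abs{\tilde v_t}^2\tilde\rho_t)<\infty$. Then $W_2^2(\rho_t,\tilde\rho_t)$ is absolutely continuous, and for almost every $t$,
\begin{equation*}
   \frac{\mathrm d}{\mathrm dt}W_2^2(\rho_t,\tilde\rho_t)
   =2\int\bigl(y-\Theta_t(y)\bigr)\cdot\bigl(v_t(y)-\tilde v_t(\Theta_t(y))\bigr)\rho_t(y)\ud y .
\end{equation*}

\item[(F3)] \emph{Talagrand's inequality} \cite{Tal96}. If $\gamma$ is Gaussian with covariance at most $sI$, then $W_2^2(\nu,\gamma)\le2s\Ent(\nu\mid\gamma)$ for all $\nu$.

\item[(F4)] Both $\Ent$ and $W_2$ are jointly lower semicontinuous under weak convergence. On $\RR^{\NN}$, relative entropy is the increasing limit of the relative entropies of the first $n$ coordinates. If $\nu(A)\le\e^{-L}$ with $L>0$, the variational formula for entropy gives
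\begin{equation}\label{eq:ent-set}
   L\,\mu(A)\le\Ent(\mu\mid\nu)+\log2 .
\end{equation}
\end{enumerate}

The next lemma is the Gaussian case of Wang's Harnack inequality~\cite{Wan97}.

\begin{lemma}\label{lem:harnack}
For Borel $f\ge0$ on $\RR^n$, $t>0$ and $p>1$,
\begin{equation}\label{eq:harnack}
   P_tf(y)\le\bigl(P_tf^p(y')\bigr)^{1/p}\exp\Bigl(\frac{\abs{y-y'}^2}{2t(p-1)}\Bigr).
\end{equation}
If $0\le f\le1$ and $f$ is not zero almost everywhere, then $\sqrt{-\log P_tf}$ is $(2t)^{-1/2}$-Lipschitz.
\end{lemma}

\begin{proof}
Let $p'=p/(p-1)$. The density of $\gamma_t(y,\cdot)$ with respect to $\gamma_t(y',\cdot)$ has $L^{p'}$ norm $\exp(\abs c^2/(2(p-1)))$, where $c=Q_t^{-1/2}\e^{-t\Lambda}(y-y')$. H\"older's inequality and \eqref{eq:Q} give \eqref{eq:harnack}. If $f\le1$, then $f^p\le f$, so $u=\sqrt{-\log P_tf}$ satisfies $u(y')^2\le p\,u(y)^2+p'\abs{y-y'}^2/(2t)$. The infimum of the right-hand side over $p$ is $(u(y)+\abs{y-y'}/\sqrt{2t})^2$.
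\end{proof}

The integral $\frac12\int\EE\,\cD(a_t)\ud t$ occurs in Gantert's theory of specific relative entropy~\cite{Gan91}, and F\"ollmer~\cite{Fol22} showed that it controls a transport distance. We need the following elementary version.

\begin{lemma}[Synchronous coupling]\label{lem:coupling}
Let $X$ be an It\^o process in $\RR^n$ with $X_0=x$ and $\cA(T)<\infty$. Then $X$ solves \eqref{eq:sde} on $[0,T]$ for a Brownian motion $W$, and $W_2^2(\mu_t,\gamma_t(x,\cdot))\le\cA(t)$ for $t\le T$.
\end{lemma}

\begin{proof}
The matrix $a_t$ is invertible almost everywhere, so $W=\int a^{-1/2}\ud M$ is a Brownian motion by L\'evy's theorem. Set
\begin{equation}\label{eq:Delta}
   \Delta_t=\int_0^t\e^{-(t-s)\Lambda}(a_s^{1/2}-I)\ud W_s+\int_0^t\e^{-(t-s)\Lambda}b_s\ud s .
\end{equation}
Then $X_t-\Delta_t$ has law $\gamma_t(x,\cdot)$. The It\^o isometry, Minkowski's inequality and \eqref{eq:D-bounds} give $\EE\abs{\Delta_t}^2\le\cA(t)$.
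\end{proof}

\begin{lemma}[Conditioning]\label{lem:conditioning}
Let $X$ be an It\^o process in $\RR^n$ on $[0,\infty)$, let $S$ be a stopping time, and put $\tilde X_t=X_{S+t}-\e^{-t\Lambda}X_S$ on $\{S<\infty\}$. If $A\in\mathcal F_S$, $A\subset\{S<\infty\}$ and $\PP(A)>0$, then under $\PP(\cdot\mid A)$ the process $\tilde X$ is an It\^o process started at $0$, with characteristics $(a_{S+t},b_{S+t})$. Almost surely on $\{S<\infty\}$, the conditional law of $\tilde X$ given $(S,X_S)$ is a weak limit of laws of this form.
\end{lemma}

\begin{proof}
The first claim follows from optional sampling. For the second, choose increasing finite partitions of $\{S<\infty\}$ that generate $\sigma(S,X_S)$. Apply martingale convergence to a countable convergence-determining family of bounded continuous functions on $C([0,\infty);\RR^n)$.
\end{proof}

\section{Space-time entropy inequality}\label{sec:entropy}

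We first prove a differential inequality for finite-dimensional processes with bounded characteristics, smoothed by an independent Gaussian vector. We then remove these restrictions.

\subsection{The differential inequality for smoothed processes}
The following one-sided integration by parts makes regularity theory for the Brenier map unnecessary.

\begin{lemma}\label{lem:ibp}
Let $\Theta$ be the gradient of a finite convex function on $\RR^n$. Let $\zeta\sim\mathcal N(0,\Sigma)$ with $\Sigma>0$, and let $z\in\RR^n$ satisfy $\EE\abs{\Theta(z+\zeta)}^2<\infty$. Then, for every matrix $a\ge0$,
\begin{equation*}
   \EE\bigl[(z+\zeta-\Theta(z+\zeta))\cdot a\Sigma^{-1}\zeta\bigr]
   \le\EE\tr\bigl(a(I-\nabla\Theta(z+\zeta))\bigr).
\end{equation*}
\end{lemma}

\begin{proof}
Let $g$ be the density of $z+\zeta$, so that $\nabla g(y)=-\Sigma^{-1}(y-z)g(y)$. Take smooth compactly supported cutoffs $0\le\chi_R\uparrow1$ with $\abs{\nabla\chi_R}\le C/R$. The distributional derivative of $\Theta$ is a positive semidefinite matrix of measures. Discarding its singular part gives
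\begin{equation*}
   -\int\Theta\cdot a\nabla(\chi_Rg)\ud y\ge\int\chi_Rg\tr(a\nabla\Theta)\ud y .
\end{equation*}
Let $R\to\infty$, using dominated convergence on the left and monotone convergence on the right. We obtain $\EE[\Theta(z+\zeta)\cdot a\Sigma^{-1}\zeta]\ge\EE\tr(a\nabla\Theta(z+\zeta))$. Subtract this from the identity $\EE[(z+\zeta)\cdot a\Sigma^{-1}\zeta]=\tr a$.
\end{proof}

\begin{proposition}\label{prop:differential}
Let $X$ be an It\^o process in $\RR^n$ with $X_0=0$, bounded characteristics and $\cA(T)<\infty$. For $\varepsilon>0$ set
\begin{equation*}
   \Sigma_t=\e^{-2t\Lambda}Q_\varepsilon,\qquad
   \mu_t^\varepsilon=\mu_t*\mathcal N(0,\Sigma_t),\qquad
   w(t)=W_2^2(\mu^\varepsilon_t,\gamma_{t+\varepsilon}).
\end{equation*}
Then $w$ is absolutely continuous, $w(0)=0$, and $w\le\cA$. For almost every $t\in(0,T)$,
\begin{equation}\label{eq:differential}
   w'(t)+\Ent(\mu^\varepsilon_t\mid\gamma_{t+\varepsilon})
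   \le\EE\,\cD(a_t)+2\bigl(w(t)\,\EE\abs{b_t}^2\bigr)^{1/2}+\frac{w(t)}{2t}.
\end{equation}
\end{proposition}

\begin{proof}
Since $Q_t+\Sigma_t=Q_{t+\varepsilon}$, we have $\gamma_{t+\varepsilon}=\gamma_t*\mathcal N(0,\Sigma_t)$. Convolution does not increase $W_2$, so Lemma~\ref{lem:coupling} gives $w\le\cA$ and $w(0)=0$.

\smallskip
\noindent\emph{Step 1: continuity equations.}
Let $\zeta_0\sim\mathcal N(0,Q_\varepsilon)$ be independent of the whole filtration, and put $\zeta_t=\e^{-t\Lambda}\zeta_0$. After adjoining $\zeta_0$ to $\mathcal F_0$, the process $Y_t=X_t+\zeta_t$ is an It\^o process with characteristics $(a,b)$. Its law $\mu_t^\varepsilon$ has the smooth, bounded, positive density $\rho_t(y)=\EE\,g_t(y-X_t)$, where $g_t$ is the density of $\mathcal N(0,\Sigma_t)$.

For $\varphi\in C_c^\infty(\RR^n)$, integration by parts in $\zeta_t$ gives
\begin{equation*}
   \EE\tr\bigl(a_t\nabla^2\varphi(Y_t)\bigr)=\EE\bigl[\nabla\varphi(Y_t)\cdot a_t\Sigma_t^{-1}\zeta_t\bigr].
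\end{equation*}
By It\^o's formula, $\rho_t$ therefore solves the continuity equation with velocity
\begin{align*}
   v_t(y)&=\EE\bigl[b_t-\Lambda Y_t+\tfrac12a_t\Sigma_t^{-1}\zeta_t\bigm|Y_t=y\bigr]\\
   &=-\Lambda y+\rho_t(y)^{-1}\,\EE\bigl[\bigl(b_t+\tfrac12a_t\Sigma_t^{-1}(y-X_t)\bigr)g_t(y-X_t)\bigr].
\end{align*}
The first expression shows that $\int\abs{v_t}^2\rho_t$ is bounded on $[0,T]$. The second shows that $v_t$ is locally Lipschitz, uniformly in $t$. The curve $\gamma_{t+\varepsilon}$ solves the continuity equation with velocity $\tilde v_t(y)=(\frac12Q_{t+\varepsilon}^{-1}-\Lambda)y$. Hence (F2) applies.

Fix a time $t$ at which the formula in (F2) holds and $\EE\,\cD(a_t)<\infty$, and drop it from the notation. Write $Q=Q_{t+\varepsilon}$. Let $\Theta$ be the Brenier map from $\mu^\varepsilon_t$ to $\gamma_{t+\varepsilon}$, and let $\xi=Y-\Theta(Y)$. Then $\EE\abs\xi^2=w$, and
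\begin{equation}\label{eq:wprime}
   w'=2\EE[\xi\cdot b]-2\EE[\xi\cdot\Lambda\xi]+\EE[\xi\cdot a\Sigma^{-1}\zeta]-\EE[\xi\cdot Q^{-1}\Theta(Y)].
\end{equation}

\smallskip
\noindent\emph{Step 2: the entropy.}
The variable $\log\rho(Y)$ is integrable, because $\rho$ is bounded and has a finite second moment. By (F1), $\nabla\Theta(Y)$ is almost surely positive definite, $\log\det\nabla\Theta(Y)$ is integrable, and
\begin{equation}\label{eq:MA}
\begin{aligned}
   \Ent(\mu^\varepsilon_t\mid\gamma_{t+\varepsilon})
   &=\EE\bigl[\log\det\nabla\Theta(Y)+\tfrac12Y\cdot Q^{-1}Y-\tfrac12\Theta(Y)\cdot Q^{-1}\Theta(Y)\bigr]\\
   &=\EE\bigl[\log\det\nabla\Theta(Y)+\xi\cdot Q^{-1}\Theta(Y)+\tfrac12\xi\cdot Q^{-1}\xi\bigr].
\end{aligned}
\end{equation}

\smallskip
\noindent\emph{Step 3: the covariance term.}
The vector $\zeta$ is independent of $(X_t,a_t)$, and $\EE\abs{\Theta(Y)}^2<\infty$. We may thus apply Lemma~\ref{lem:ibp} conditionally on $(X_t,a_t)$. Together with \eqref{eq:stress}, it gives
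\begin{equation}\label{eq:cov-term}
   \EE[\xi\cdot a\Sigma^{-1}\zeta]\le\EE\,\cD(a)-\EE\log\det\nabla\Theta(Y).
\end{equation}
Add \eqref{eq:wprime} and \eqref{eq:MA}, and insert \eqref{eq:cov-term}. The determinants cancel, and so do the terms containing $Q^{-1}\Theta(Y)$. What remains is
\begin{equation*}
   w'+\Ent(\mu^\varepsilon_t\mid\gamma_{t+\varepsilon})
   \le\EE\,\cD(a)+2\EE[\xi\cdot b]+\EE\bigl[\xi\cdot(\tfrac12Q^{-1}-2\Lambda)\xi\bigr].
\end{equation*}
By \eqref{eq:Q} and $\Lambda\ge0$, the last term is at most $w/(2t)$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Extension to general It\^o processes}

\begin{theorem}[Space-time entropy inequality]\label{thm:entropy}
Let $X$ be an It\^o process in $\RR^n$ or $\RR^{\NN}$ with $X_0=x$, and let $\cA$ be its action \eqref{eq:action}. Then
\begin{equation}\label{eq:entropy}
   \int_0^T\Ent\bigl(\mu_t\mid\gamma_t(x,\cdot)\bigr)\ud t
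   \le \cA(T)+\int_0^T\frac{\cA(t)}{2t}\ud t .
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $\cA(T)<\infty$ and, after subtracting $\e^{-t\Lambda}x$, that $x=0$. Suppose first that the dimension is finite and the characteristics are bounded. Write $\cA=(\sqrt F+B)^2$, where $F(t)=\int_0^t\EE\,\cD(a_s)\ud s$ and $B(t)=\int_0^t(\EE\abs{b_s}^2)^{1/2}\ud s$. Since $F$ is nondecreasing,
\begin{equation*}
   \int_0^T\bigl(F'+2\sqrt{\cA}\,B'\bigr)\ud t\le F(T)+2\sqrt{F(T)}\,B(T)+B(T)^2=\cA(T).
\end{equation*}
Integrate \eqref{eq:differential}, using $w(0)=0$ and $0\le w\le\cA$. This bounds $\int_0^T\Ent(\mu_t^\varepsilon\mid\gamma_{t+\varepsilon})\ud t$ by the right-hand side of \eqref{eq:entropy}. Letting $\varepsilon\downarrow0$, we obtain \eqref{eq:entropy} from (F4) and Fatou's lemma.

For unbounded characteristics, take $W$ from Lemma~\ref{lem:coupling}. Let $X^k$ solve \eqref{eq:sde} with $(a_t,b_t)$ replaced by $(I,0)$ whenever $\norm{a_t}+\abs{b_t}>k$. Its action is at most $\cA$. By \eqref{eq:Delta} and dominated convergence, $X^k_t\to X_t$ in $L^2$ for each $t$. Lower semicontinuity again gives \eqref{eq:entropy}.

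In $\RR^{\NN}$, the action of the first $n$ coordinates is at most $\cA$. The result follows from (F4) and monotone convergence.
\end{proof}

We will use the theorem at all time scales, in the following conditional form.

\begin{corollary}\label{cor:conditional}
Let $X$ be an It\^o process in $\RR^n$ on $[0,\infty)$ such that
\begin{equation}\label{eq:standing}
   \cD(a_t)+\abs{b_t}^2\le K\quad\text{for all }t,\qquad b_t=0\quad\text{for }t>1 .
\end{equation}
Let $S$ be a stopping time, and let $\mu^S_t$ be the time-$t$ marginal of the conditional law of $X_{S+\cdot}$ given $(S,X_S)$. Almost surely on $\{S<\infty\}$, for all $t>0$,
\begin{equation}\label{eq:conditional}
   W_2^2\bigl(\mu^S_t,\gamma_t(X_S,\cdot)\bigr)\le2Kt,\qquad
   \frac1t\int_0^t\Ent\bigl(\mu^S_s\mid\gamma_s(X_S,\cdot)\bigr)\ud s\le3K .
\end{equation}
\end{corollary}

\begin{proof}
Under \eqref{eq:standing}, the Cauchy--Schwarz inequality gives
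\begin{equation*}
   \cA(t)\le2\int_0^t\EE\,\cD(a_s)\ud s+2\min\{t,1\}\int_0^t\EE\abs{b_s}^2\ud s\le2Kt .
\end{equation*}
For a deterministic starting point and $S=0$, the claim follows from Lemma~\ref{lem:coupling} and Theorem~\ref{thm:entropy}. The shifted characteristics also satisfy \eqref{eq:standing}, and both bounds are preserved under weak limits of path laws. Lemma~\ref{lem:conditioning} therefore gives the general case.
\end{proof}

\section{The stopping-time estimate}\label{sec:stopping}

In this section $X$ is an It\^o process in $\RR^n$ that starts at $x$ and satisfies \eqref{eq:standing}. We compare two probability measures on $(0,1)\times\RR^n$:
\begin{equation*}
   \cO(E)=\EE\int_0^1\mathbf 1_E(t,X_t)\ud t,\qquad
   m(E)=\int_0^1\gamma_t(x,E_t)\ud t ,
\end{equation*}
where $E_t=\{y:(t,y)\in E\}$. Put
\begin{equation}\label{eq:L}
   L=256\,(3K+1).
\end{equation}
Fix an open set $E\subset(0,1)\times\RR^n$. Define its maximal function and its enlargement by
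\begin{gather*}
   \mathcal M(r,y)=\sup_{h>0}\frac1h\int_0^h\gamma_s(y,E_{r+s})\ud s,\\
   E^+=\bigl\{(r,y)\in(0,1)\times\RR^n:\ \mathcal M(r,y)>\tfrac12\e^{-120L}\bigr\}.
\end{gather*}
The corresponding random sets of times are $\cE=\{t:(t,X_t)\in E\}$ and $\cE^+=\{t:(t,X_t)\in E^+\}$.

\begin{lemma}\label{lem:enlargement}
The set $E^+$ is open, and $m(E^+)\le\e^{241L}\,m(E)$.
\end{lemma}

\begin{proof}
Since $E$ is open, Fatou's lemma shows that $\mathcal M$ is lower semicontinuous. Hence $E^+$ is open. Let $Y$ be the Ornstein--Uhlenbeck process with kernels $\gamma_t$ started at $x$, and set
\begin{equation*}
   \Phi(t)=\mathbf 1_E(t,Y_t),\qquad \Phi^*(r)=\sup_{h>0}\frac1h\int_r^{r+h}\Phi(t)\ud t .
\end{equation*}
The Markov property gives $\mathcal M(r,Y_r)\le\EE[\Phi^*(r)\mid Y_r]$. By Jensen's inequality and the one-sided Hardy--Littlewood inequality $\norm{\Phi^*}_{L^2(\RR)}\le2\norm\Phi_{L^2(\RR)}$,
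\begin{equation*}
   \int\mathcal M^2\ud m\le\EE\int_0^1\Phi^*(r)^2\ud r\le4\,m(E).
\end{equation*}
Chebyshev's inequality gives $m(E^+)\le16\,\e^{240L}m(E)\le\e^{241L}m(E)$.
\end{proof}

We now construct the decomposition. Let $\mathcal I$ be the family of dyadic intervals
\begin{equation*}
   J=[kh,(k+1)h),\qquad h\in2^{\mathbb Z},\quad k\in\{2,3,4,\dots\}.
\end{equation*}
Call $J$ a \emph{root} if $k\in\{2,3\}$. The roots partition $(0,\infty)$. Every other $J\in\mathcal I$ has its dyadic parent $\hat J$ in $\mathcal I$. To each $J$ we attach the \emph{inspection period}
\begin{equation*}
   V_J=[d_J,e_J),\qquad d_J=2h\bigl(\lfloor k/2\rfloor-1\bigr),\qquad e_J=(k-1)h .
\end{equation*}
Then $d_J\in\{(k-3)h,(k-2)h\}$. Moreover $d_J=0$ if $J$ is a root, and $d_J=e_{\hat J}>0$ otherwise. Thus the inspection of an interval begins when that of its parent ends.

For $0\le r\le kh$, let
\begin{equation*}
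   N_J(r,y)=\frac1h\int_J\gamma_{t-r}(y,E_t)\ud t\in[0,1].
\end{equation*}
This is the expected fraction of $J$ that the Gaussian process started from $(r,y)$ spends in $E$. It is continuous on $[0,e_J]\times\RR^n$. Call $J$ \emph{marked} if $N_J(r,X_r)\ge\e^{-L}$ for some $r\in V_J$. Call $J$ \emph{selected} if it is marked and none of its ancestors in $\mathcal I$ is marked. For selected $J$, let $S_J$ be the first such $r$. Otherwise put $S_J=\infty$.

\begin{lemma}[Selected intervals]\label{lem:selection}
Each $S_J$ is a stopping time. The selected intervals are disjoint and cover $\cE$. Moreover,
\begin{equation}\label{eq:level}
   \e^{-L}\le N_J(S_J,X_{S_J})\le2\e^{-L}\qquad\text{on }\{0<S_J<\infty\},
\end{equation}
and the intervals with $S_J=0$ have total length at most $\e^Lm(E)$.
\end{lemma}

\begin{proof}
Whether an ancestor of $J$ is marked is known at time $d_J$. Hence $S_J$ is a stopping time. Two selected intervals cannot be nested, so they are disjoint.

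Let $t\in\cE$, and let $J_0\supset J_1\supset\cdots$ be the intervals of $\mathcal I$ that contain $t$. Then $d_{J_i}\to t$. Since $E$ is open and $X$ is continuous, $N_{J_i}(d_{J_i},X_{d_{J_i}})\to1$. Some $J_i$ is therefore marked, and the first marked one is selected.

If $d_J<S_J<\infty$, continuity gives $N_J(S_J,X_{S_J})=\e^{-L}$. If $S_J=d_J>0$, the parent is not marked, so $N_{\hat J}(r,X_r)<\e^{-L}$ on $V_{\hat J}$. Letting $r\uparrow e_{\hat J}=d_J$ and using $N_J\le2N_{\hat J}$ proves \eqref{eq:level}.

Finally, if $S_J=0$, then $m(E\cap(J\times\RR^n))=\abs J\,N_J(0,x)\ge\e^{-L}\abs J$. Sum this over the disjoint intervals in question.
\end{proof}

The next two lemmas show that the process spends little of a selected interval in $E$, but spends a definite time in $E^+$ just before that interval.

\begin{lemma}\label{lem:upper}
On $\{0<S_J<\infty\}$ we have $\EE\bigl[\,\abs{\cE\cap J}\bigm|S_J,X_{S_J}\bigr]\le\abs J/64$.
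\end{lemma}

\begin{proof}
Write $S=S_J$ and $h=\abs J$. Then $J\subset[S,S+4h]$. On $[0,4h]\times\RR^n$ consider the probability measures
\begin{equation*}
   \frac{\mathrm ds}{4h}\,\mu^S_s(\mathrm dy)\qquad\text{and}\qquad\frac{\mathrm ds}{4h}\,\gamma_s(X_S,\mathrm dy).
\end{equation*}
By \eqref{eq:conditional}, the entropy of the first relative to the second is at most $3K$. By \eqref{eq:level}, the second gives mass $N_J(S,X_S)/4\le\e^{-L}$ to the set $\{(s,y):S+s\in J,\ y\in E_{S+s}\}$. Hence \eqref{eq:ent-set} bounds the conditional expectation by $4h(3K+\log2)/L\le h/64$.
\end{proof}

\begin{lemma}\label{lem:lower}
For $J=[kh,(k+1)h)$, let $U_J=[(k-1)h,(k-\frac12)h]$. On $\{0<S_J<\infty\}$,
\begin{equation*}
   \PP\bigl(\abs{\cE^+\cap U_J}\ge h/4\bigm|S_J,X_{S_J}\bigr)\ge\tfrac12 .
\end{equation*}
\end{lemma}

\begin{proof}
Write $S=S_J$ and condition on $(S,X_S)$. A selected interval meets $(0,1)$, so $U_J\subset(0,1)$. Fix $r\in U_J$ and put $s=r-S$, so that $0<s\le5h/2$. Let
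\begin{equation*}
   g=N_J(r,\cdot),\qquad u=\sqrt{-\log g},\qquad\gamma=\gamma_s(X_S,\cdot).
\end{equation*}
The semigroup property gives $\int g\ud\gamma=N_J(S,X_S)\ge\e^{-L}$ and $g=P_{h/2}N_J(r+h/2,\cdot)$. By Lemma~\ref{lem:harnack}, the function $u$ is $h^{-1/2}$-Lipschitz.

Let $\nu$ be the probability measure proportional to $g\gamma$. Then
\begin{equation*}
   \Ent(\nu\mid\gamma)+\int u^2\ud\nu=-\log\int g\ud\gamma\le L ,
\end{equation*}
and both terms on the left are nonnegative. By (F3) and \eqref{eq:Q}, $W_2^2(\nu,\gamma)\le5hL$. By \eqref{eq:conditional}, $W_2^2(\mu^S_s,\gamma)\le5hK\le5hL$. Consequently,
\begin{equation*}
   \norm u_{L^2(\mu^S_s)}\le\norm u_{L^2(\nu)}+h^{-1/2}W_2(\nu,\mu^S_s)
   \le(1+2\sqrt5)\sqrt L\le\sqrt{30L}.
\end{equation*}
By Markov's inequality, $g(X_r)>\e^{-120L}$ with conditional probability at least $3/4$. Since $J\subset[r,r+2h]$, we have $g\le2\mathcal M(r,\cdot)$. Hence this event implies $r\in\cE^+$.

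Integrating over $r\in U_J$, we find that $\abs{U_J\setminus\cE^+}$ has conditional mean at most $h/8$. It is therefore at most $h/4$ with conditional probability at least $1/2$. As $\abs{U_J}=h/2$, the claim follows.
\end{proof}

\begin{proposition}[One-step estimate]\label{prop:one-step}
For every open set $E\subset(0,1)\times\RR^n$,
\begin{equation}\label{eq:one-step}
   \cO(E)\le\tfrac12\,\cO(E^+)+\e^Lm(E).
\end{equation}
\end{proposition}

\begin{proof}
Let $R$ be the total length of the intervals with $0<S_J<\infty$. Lemmas~\ref{lem:selection} and~\ref{lem:upper} give
\begin{equation}\label{eq:first-half}
   \cO(E)\le\tfrac1{64}\,\EE R+\e^Lm(E).
\end{equation}
Call such an interval \emph{good} if $\abs{\cE^+\cap U_J}\ge\abs J/4$, and let $R'$ be the total length of the good intervals. Lemma~\ref{lem:lower} gives $\EE R\le2\,\EE R'$.

For a good interval $J$, the doubled interval $J^*=[(k-1)h,(k+1)h)$ contains $J$ and $U_J$. Hence $\abs{J^*}\le8\abs{\cE^+\cap J^*}$. Any finite family of intervals has a subfamily with the same union that covers no point more than twice. Apply this to the doubles of finitely many good intervals. Since the good intervals themselves are disjoint, their total length is at most $16\abs{\cE^+}$. Thus $R'\le16\abs{\cE^+}$, and $\EE R\le32\,\cO(E^+)$. Inserting this in \eqref{eq:first-half} proves \eqref{eq:one-step}.
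\end{proof}

\section{Dimension-free Krylov estimate}\label{sec:krylov}

We now iterate Proposition~\ref{prop:one-step}. For $K\ge0$, set $q_K=10^6(1+K)$.

\begin{theorem}[Krylov's estimate in infinite dimensions]\label{thm:krylov}
Let $X$ be an It\^o process in $\RR^n$ or $\RR^{\NN}$ on $[0,T]$, with $X_0=x$. Suppose that
\begin{equation}\label{eq:K}
   \cD(a_t)+T\abs{b_t}^2\le K\qquad\mathrm dt\otimes\PP\text{-almost everywhere}.
\end{equation}
Then, for every $q\ge q_K$ and every Borel function $f\ge0$,
\begin{equation}\label{eq:krylov}
   \frac1T\,\EE\int_0^Tf(t,X_t)\ud t
   \le4\biggl(\frac1T\int_0^T\!\!\int f(t,y)^q\,\gamma_t(x,\mathrm dy)\ud t\biggr)^{1/q}.
\end{equation}
\end{theorem}

\begin{proof}
Passing to $T^{-1/2}X_{Tt}$ replaces $(\Lambda,a,b)$ by $(T\Lambda,a,\sqrt T\,b)$, so we may take $T=1$. Set $(a_t,b_t)=(I,0)$ on the null set where \eqref{eq:K} fails. Continue the process after time $1$ with characteristics $(I,0)$, enlarging the probability space if necessary. Then \eqref{eq:standing} holds. With $A=\e^{241L}$, we claim that every Borel set $E$ satisfies
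\begin{equation}\label{eq:power}
   \cO(E)\le4\,m(E)^\theta,\qquad\theta=\frac{\log2}{\log A}.
\end{equation}

First let the dimension be finite, and let $E$ be open and nonempty. Define $E^{(0)}=E$ and $E^{(j+1)}=(E^{(j)})^+$. By Lemma~\ref{lem:enlargement}, these sets are open and $m(E^{(j)})\le A^jm(E)$. Apply \eqref{eq:one-step} $k$ times. Since $\cO\le1$, $A\ge4$ and $\e^L\le A/4$,
\begin{equation*}
   \cO(E)\le2^{-k}+\e^Lm(E)\sum_{j<k}(A/2)^j\le2^{-k}\bigl(1+A^km(E)\bigr).
\end{equation*}
Take the largest $k\ge0$ with $A^km(E)\le1$. Then $2^{-k}\le2\,m(E)^\theta$, which proves \eqref{eq:power} for open sets. Outer regularity of $m$ extends it to Borel sets.

In $\RR^{\NN}$, the finite-dimensional case gives \eqref{eq:power} for sets that depend on $t$ and finitely many coordinates. These sets form an algebra that generates the Borel $\sigma$-field. Every Borel set can thus be approximated by them in the measure $\cO+m$, and \eqref{eq:power} holds in general.

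By \eqref{eq:L}, $2/\theta=482\cdot256\,(3K+1)/\log2\le q_K$. Suppose that $\norm f_{L^q(m)}\le1$. For $s\ge1$, \eqref{eq:power} gives $\cO(f>s)\le4s^{-q\theta}\le4s^{-2}$. Therefore
\begin{equation*}
   \int f\ud\cO\le\int_0^\infty\min\{1,4s^{-2}\}\ud s=4 ,
\end{equation*}
and \eqref{eq:krylov} follows by homogeneity.
\end{proof}

The classical radial operator of Gilbarg--Serrin and Pucci shows that $q_K$ has the correct order, even for compactly supported functions.

\begin{proposition}[Optimal order of the exponent]\label{prop:sharp}
Let $1\le q<1+K$. For all large $n$, there is an It\^o process in $\RR^n$ with $\Lambda=0$, $b=0$ and $\cD(a_t)\le K$ for which \eqref{eq:krylov} with $T=1$ fails, whatever constant replaces $4$.
\end{proposition}

\begin{proof}
Let $a(y)=I+K\,y\otimes y/\abs y^2$, so that $\cD(a(y))=K-\log(1+K)\le K$. Solve $\ud X=a(X)^{1/2}\ud W$ from a unit vector $x$. By It\^o's formula, $\abs{X_{t/(1+K)}}$ is a Bessel process of dimension
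\begin{equation*}
   d=1+\frac{n-1}{1+K}.
\end{equation*}
For large $n$ we have $d\ge2$, so the process never reaches the origin. Let $f_\varepsilon$ be the indicator function of $[\frac12,1]\times\{\abs y\le\varepsilon\}$, with $\varepsilon\le1$. The Bessel transition density gives $\int f_\varepsilon\ud\cO\ge c\,\varepsilon^d$, whereas $\norm{f_\varepsilon}_{L^q(m)}\le C\varepsilon^{n/q}$. The estimate thus forces $q\ge n/d$, and $n/d\to1+K$ as $n\to\infty$.
\end{proof}

Our first application is existence. Its proof is given in Appendix~\ref{app:existence}.

\begin{corollary}[Weak existence for Borel coefficients]\label{cor:existence}
Let $a^{ij},b^i$ be Borel functions on $[0,T]\times\RR^{\NN}$. Suppose that $a$ is symmetric and positive semidefinite, and that $\cD(a)+T\abs b^2\le K$ everywhere. Then, for every $x\in\RR^{\NN}$, the equation
\begin{equation}\label{eq:markov-sde}
   \ud X_t=\bigl(-\Lambda X_t+b(t,X_t)\bigr)\ud t+a(t,X_t)^{1/2}\ud W_t,\qquad X_0=x,
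\end{equation}
understood coordinatewise, has a weak solution on $[0,T]$. The same holds in $\RR^n$. If $x\in\ell^2$ and $\sum_i(1+\lambda_i)^{-1}<\infty$, then $\sup_{t\le T}\EE\abs{X_t}^2<\infty$.
\end{corollary}

\begin{remark}[Maximum principle]
In $\RR^n$, let $\mathcal L=\frac12\tr(a\nabla^2)+(b-\Lambda y)\cdot\nabla$ with coefficients as in Corollary~\ref{cor:existence}. Let $u\in C^{1,2}([0,T]\times\RR^n)$ be bounded with bounded derivatives. It\^o's formula along a solution of \eqref{eq:markov-sde}, followed by \eqref{eq:krylov}, gives
\begin{equation*}
   u(0,x)\le\sup u(T,\cdot)+4\,T^{1-1/q_K}\norm{(\partial_tu+\mathcal Lu)^-}_{L^{q_K}(\gamma_t(x,\mathrm dy)\,\mathrm dt)} .
\end{equation*}
This is a parabolic Aleksandrov--Bakelman--Pucci estimate in which the dimension does not appear.
\end{remark}

Our second application concerns stationary laws.

\begin{corollary}[Stationary laws]\label{cor:stationary}
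Suppose that $\lambda_i\ge\lambda>0$ for all $i$, and let $\gamma_\infty=\mathcal N(0,(2\Lambda)^{-1})$. Let $X$ be an It\^o process in $\RR^n$ or $\RR^{\NN}$ on $[0,\infty)$ with $\cD(a_t)+\lambda^{-1}\abs{b_t}^2\le K$. If $X_t$ has the same law $\nu$ for every $t$, then
\begin{equation}\label{eq:stationary}
   \int f\ud\nu\le20\,\norm f_{L^{2q_K}(\gamma_\infty)}\qquad\text{for all Borel }f\ge0 .
\end{equation}
In particular, $\nu$ has a density in $L^p(\gamma_\infty)$ with $p=2q_K/(2q_K-1)$.
\end{corollary}

\begin{proof}
By scaling we may take $\lambda=1$. Write $q=q_K$. Bounded continuous functions of finitely many coordinates are dense in $L^{2q}(\nu+\gamma_\infty)$. We may therefore assume that the dimension is finite and that $f$ is bounded and continuous.

Let $\Delta$ be as in \eqref{eq:Delta}. Then $Y=X-\Delta$ is an Ornstein--Uhlenbeck process, and its law converges weakly to $\gamma_\infty$. Put $\kappa=1/(4K+4)$ and $G_t=\exp(\kappa\abs{\Delta_t}^2)$. By It\^o's formula and \eqref{eq:D-bounds}, the drift of $G$ is at most
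\begin{equation*}
   \kappa G\bigl(K-\abs\Delta^2+2\kappa K\abs\Delta^2\bigr)
   \le G\bigl(\tfrac14-\tfrac12\kappa\abs\Delta^2\bigr)\le-\tfrac14G+\tfrac12\e .
\end{equation*}
For the last inequality, distinguish the cases $\kappa\abs\Delta^2\ge1$ and $\kappa\abs\Delta^2<1$. Since $G_0=1$, localization and Fatou's lemma give $\EE G_s\le2\e<6$ for all $s$.

Apply Theorem~\ref{thm:krylov} on $[s,s+1]$, conditionally on $X_s$. This is permitted by Lemma~\ref{lem:conditioning}. We obtain
\begin{equation*}
   \frac12\int f\ud\nu=\EE\int_{1/2}^1f(X_{s+t})\ud t
   \le4\,\EE\Bigl(\int_{1/2}^1P_tf^q(X_s)\ud t\Bigr)^{1/q}.
\end{equation*}
For $t\ge1/2$, inequality \eqref{eq:harnack} with $p=2$ gives $P_tf^q(X_s)\le\e^{\abs{\Delta_s}^2}(P_tf^{2q}(Y_s))^{1/2}$. The Cauchy--Schwarz and Jensen inequalities now yield
\begin{equation*}
   \int f\ud\nu\le8\,\bigl(\EE\,\e^{2\abs{\Delta_s}^2/q}\bigr)^{1/2}
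   \Bigl(\int_{1/2}^1\EE f^{2q}(Y_{s+t})\ud t\Bigr)^{1/(2q)} .
\end{equation*}
Since $2/q\le\kappa$, the first expectation is at most $6$. Let $s\to\infty$, and note that $8\sqrt6<20$.
\end{proof}

\appendix

\section{Proof of the existence theorem}\label{app:existence}

We follow Krylov's approximation scheme~\cite[Section 2.6]{Kry80}, with Theorem~\ref{thm:krylov} in place of \eqref{eq:classical}.

\begin{proof}[Proof of Corollary~\ref{cor:existence}]
We treat $\RR^{\NN}$, since the argument in $\RR^n$ is the same without the truncation. Take $T=1$, $q=q_K$ and $m=\gamma_t(x,\mathrm dy)\ud t$.

\smallskip
\noindent\emph{Step 1: approximation.}
The leading blocks $(a^{(k)},b^{(k)})$ take values in the compact convex set
\begin{equation*}
   C_k=\bigl\{(\alpha,\beta)\in\RR^{k\times k}_{\rm sym}\times\RR^k:\ \alpha>0,\ \cD(\alpha)+\abs\beta^2\le K\bigr\}.
\end{equation*}
Take their conditional expectation under $m$ given $(t,y_1,\dots,y_n)$. Extend it by $(I,0)$ for $t\notin[0,1]$, and mollify it in these $n+1$ variables. Both averaging operations preserve $C_k$. The conditional expectations converge in $L^q(m)$ as $n\to\infty$, by martingale convergence. For fixed $n$ the mollifications converge in $L^q(m)$, because they are bounded and the corresponding marginal of $m$ is absolutely continuous.

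We thus obtain a $C_k$-valued Lipschitz function of finitely many variables whose distance from $(a^{(k)},b^{(k)})$ in $L^q(m)$ is at most $1/k$. Complete it by the identity matrix and the zero vector, and call the result $(a_k,b_k)$. This pair satisfies $\cD(a_k)+\abs{b_k}^2\le K$. By uniform ellipticity, $a_k^{1/2}$ is Lipschitz. Equation \eqref{eq:markov-sde} with these coefficients consists of a finite Lipschitz system and independent Ornstein--Uhlenbeck equations, so it has a solution $X^k$.

\smallskip
\noindent\emph{Step 2: compactness.}
We have $a_k^{ii}\le2K+2$ and $\abs{b^i_k}\le\sqrt K$. Each coordinate of $X^k$ is therefore tight in $C([0,1])$. Along a subsequence, $X^k$ converges in law in $C([0,1])^{\NN}$ to a process $X$. Each $X^k$ satisfies \eqref{eq:krylov}. Hence so does $X$, first for bounded continuous $f$ and then, by approximation, for all Borel $f\ge0$.

\smallskip
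\noindent\emph{Step 3: identification of the limit.}
Let $\mathcal L_k$ and $\mathcal L$ be the generators with coefficients $(a_k,b_k)$ and $(a,b)$. Let $\varphi$ be a smooth, compactly supported function of finitely many coordinates. Then $\mathcal L\varphi$ is bounded, and $\mathcal L_k\varphi\to\mathcal L\varphi$ in $L^q(m)$. Fix $s<t$ and a continuous functional $F$ of the path on $[0,s]$, with $\abs F\le1$. Given $\eta>0$, choose a bounded continuous function $g$ with $\norm{g-\mathcal L\varphi}_{L^q(m)}\le\eta$. The martingale property and \eqref{eq:krylov} give
\begin{equation*}
   \Bigl|\EE\,F(X^k)\Bigl(\varphi(X^k_t)-\varphi(X^k_s)-\int_s^tg(r,X^k_r)\ud r\Bigr)\Bigr|
   \le4\,\norm{\mathcal L_k\varphi-g}_{L^q(m)} .
\end{equation*}
The functional on the left is bounded and continuous, so we may let $k\to\infty$. Next replace $g$ by $\mathcal L\varphi$, using \eqref{eq:krylov} for $X$. We find
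\begin{equation*}
   \Bigl|\EE\,F(X)\Bigl(\varphi(X_t)-\varphi(X_s)-\int_s^t\mathcal L\varphi(r,X_r)\ud r\Bigr)\Bigr|\le8\eta .
\end{equation*}
Since $\eta$ is arbitrary, $X$ solves the martingale problem for $\mathcal L$. By localization, it is an It\^o process with characteristics $(a(t,X_t),b(t,X_t))$.

By \eqref{eq:D-bounds}, the operators $a$ and $a^{-1}$ are uniformly bounded on $\ell^2$. The series $W^i=\sum_j\int(a^{-1/2})^{ij}\ud M^j$ therefore converge in $L^2$. By L\'evy's theorem they define independent Brownian motions, and $M=\int a^{1/2}\ud W$. This is \eqref{eq:markov-sde}. Finally, variation of constants gives
\begin{equation*}
   \bigl(\EE\abs{X_t}^2\bigr)^{1/2}\le\abs x+\sqrt K+\bigl((2K+2)\tr Q_1\bigr)^{1/2}\qquad(t\le1),
\end{equation*}
and $\tr Q_1<\infty$ when $\sum_i(1+\lambda_i)^{-1}<\infty$.
\end{proof}

\end{document}
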